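# Joining rigidity of singular flows on $\mathbb T^n$

Claude

*Autonomous unpublished manuscript*

**Abstract.** We classify the joinings of linear flows on tori of any dimension that are slowed down to rest at finitely many points. The flows are generated by $\alpha/\tau$, where $\tau$ has integrable power singularities and $\alpha$ lies in an explicit set of full measure. We show that every ergodic joining of two such flows is either the product or comes from a common finite cover on which the two time changes are cohomologous. For smooth vector fields $p\alpha$ with one non-degenerate zero, in dimension $n\ge3$, two flows are either disjoint or topologically conjugate. The frequency and the 3-jet of $p$ at the zero decide which case occurs. These flows have minimal self-joinings, and they give a positive answer to Ratner's problem on joining rigid classes of time changes. The proof replaces Ratner's property by an ergodic theorem with growing shifts.

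## 1. Introduction

We study joinings in the following class of time changes of linear flows. Let $n\ge2$, $\alpha\in\mathbb R^n$ and $\gamma\in(1,n)$, and let $\Sigma\subset\mathbb T^n$ be finite and non-empty. Let $\tau$ be smooth and positive on $\mathbb T^n\setminus\Sigma$, and assume that near each $a\in\Sigma$
$$\tau(a+x)=\tau_a(x)+f_a(x),\qquad |D^jf_a(x)|\le C_j|x|^{-\gamma_1-j}\quad(j\ge0).$$
Here $1<\gamma_1<\gamma$, and $\tau_a$ is smooth and positive on $\mathbb R^n\setminus\{0\}$ and homogeneous of degree $-\gamma$. Multiplying $\alpha$ and $\tau$ by the same constant, we normalize $\int\tau\,dx=1$.

The vector field $\alpha/\tau$ is $C^1$ and vanishes exactly on $\Sigma$. We call its flow $(T_t)$ the *singular flow of degree $\gamma$* with data $(\alpha,\tau)$. It preserves the probability measure $\mu=\tau\,dx$.

For $n=2$ these are flows of Kochergin type. For $n\ge3$ the basic examples, with $\gamma=2$, are the vector fields $p\alpha$ where $p\geq0$ is smooth and has non-degenerate zeros. One of them is
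$$\dot x=(\sin^2\pi x_1+\dots+\sin^2\pi x_n)\,\alpha. \tag{1.1}$$

We impose a Diophantine condition (D), given in Definition 2.3. For every $\Sigma$ it holds for almost every $\alpha$. If $\Sigma$ is one point, it also holds for all badly approximable vectors, such as $(1,2^{1/3},2^{2/3})$. Our main result is the following.

**Theorem 1.** *Let $(T_t)$ and $(T'_t)$ be singular flows on $\mathbb T^n$ and $\mathbb T^{n'}$, of degrees $\gamma$ and $\gamma'$, whose data $(\alpha,\tau)$ and $(\alpha',\tau')$ satisfy (D). Let $\rho\ne\mu\otimes\mu'$ be an ergodic joining.*

*Then $n=n'$ and $\gamma=\gamma'$. There are $A\in GL_n(\mathbb Q)$ with $A\alpha=\alpha'$, a vector $\theta\in\mathbb R^n$, and a measurable function $\xi$ on the torus $\tilde M=\mathbb R^n/(\mathbb Z^n\cap A^{-1}\mathbb Z^n)$ such that, for every $s$ and almost every $x$,*
$$\xi(x+s\alpha)-\xi(x)=\int_0^s\big[\tau(x+\sigma\alpha)-\tau'(Ax+\theta+\sigma\alpha')\big]\,d\sigma. \tag{1.2}$$
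*The joining $\rho$ is the image of the probability measure $\tau\,dx$ on $\tilde M$ under*
$$x\mapsto\big(x,\;T'_{\xi(x)}(Ax+\theta)\big).$$
*Conversely, every such triple $(A,\theta,\xi)$ defines an ergodic joining other than the product.*

In particular, the dimension, the degree and the class of $\alpha$ modulo $GL_n(\mathbb Q)$ are measure-theoretic invariants. Flows that differ in any of them are disjoint.

Theorem 1 is the analogue of Ratner's theorem [Ra2] on time changes of horocycle flows. In Problem 3 of [Ra2], Ratner asked for other flows whose smooth time changes are *joining rigid*. For Diophantine linear flows this holds for a trivial reason: by Kolmogorov's argument [Kol], $p\alpha$ is smoothly linearizable whenever $p>0$. Dong and Kanigowski [DK] found examples in which disjointness occurs as well. They showed that von Neumann flows on $\mathbb T^2$ with one singularity are disjoint when their jumps differ in absolute value.

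A generic function on the boundary of Kolmogorov's cone $\{p>0\}$ has one zero, which is non-degenerate. In this case we solve (1.2) explicitly. Place the zero at the origin and write $p=P_2+P_3+O(|x|^4)$, with $P_j$ homogeneous of degree $j$. For $x\notin\mathbb R\alpha$ put
$$I_p(x)=\int_{\mathbb R}\frac{ds}{P_2(x+s\alpha)},\qquad J_p(x)=\lim_{L\to\infty}\int_{-L}^{L}\frac{P_3}{P_2^2}(x+s\alpha)\,ds .$$

**Theorem 2.** *Let $n,n'\ge3$. Let $p\ge0$ and $p'\ge0$ be smooth functions on $\mathbb T^n$ and $\mathbb T^{n'}$ with a single, non-degenerate zero at the origin, and with $\int1/p=\int1/p'=1$. Let $\alpha,\alpha'$ satisfy (D). The flows of $p\alpha$ and $p'\alpha'$ are disjoint unless $n=n'$ and some $A\in GL_n(\mathbb Z)$ satisfies*
$$A\alpha=\alpha',\qquad I_p=I_{p'}\circ A,\qquad J_p=J_{p'}\circ A. \tag{1.3}$$
*If (1.3) holds, the flows are conjugate by a measure-preserving homeomorphism $\Phi$. Their ergodic joinings are then the product and the graphs of $T'_t\circ\Phi$, $t\in\mathbb R$.*

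So every measurable isomorphism between these flows agrees almost everywhere with a homeomorphism. We also obtain an answer to Ratner's problem in every dimension.

**Corollary 1.1.** *Let $(T_t)$ be a singular flow with one singular point, satisfying (D). Let $\phi_1,\phi_2\in C^\infty(\mathbb T^n)$ be positive, with $\int\phi_1d\mu=\int\phi_2d\mu$. Then either $\phi_1$ and $\phi_2$ are cohomologous, or the corresponding time changes of $(T_t)$ are disjoint.*

*In the setting of Theorem 2, they are cohomologous if and only if $\phi_1-\phi_2$ vanishes at $0$ and its differential at $0$ vanishes on the $P_2$-orthogonal complement of $\alpha$.*

**Corollary 1.2.** *Every singular flow satisfying (D) is mixing and simple, and it is disjoint from $(T_{\lambda t})$ whenever $0<|\lambda|\ne1$. If it has one singular point, it has minimal self-joinings of all orders. In particular this holds for (1.1), for every $n\geq 3$ and almost every $\alpha$.*

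Earlier results for singular flows mostly concern surfaces. Kochergin [Koc] proved mixing for power singularities. For frequencies of bounded type, Fayad and Kanigowski [FK] showed that Ratner's property from [Ra1] can fail for such singularities, and they proved a switchable variant. Disjointness of rescalings was proved for Arnol'd flows in [KLU], and for rational rescalings of typical minimal flows in higher genus in [BU]. Zhai [Zh] proved minimal self-joinings for typical Arnol'd flows and raised the question for Kochergin flows. Over two-dimensional rotations of bounded type, Frączek and Lemańczyk [FL] obtained a Ratner property for certain piecewise smooth roofs.

To our knowledge, no classification of joinings was known for the flows considered here. We do not treat Liouville frequencies, or the borderline degree $\gamma=1$, to which jumps and logarithmic singularities of the roof correspond.

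As in [Ra1], we compare the orbits of two nearby generic points of a joining. Ratner's property and its variants require the drift between the orbits to stay in a compact set of non-zero values for a definite proportion of the time. For typical $\alpha$ there are infinitely many scales at which we have no such control. We therefore wait until the drift is polynomially large, and we exclude large drifts by an ergodic theorem with growing shifts (Proposition 3.1). Its proof adapts the layered orthogonality argument of Bourgain, Furstenberg, Katznelson and Ornstein [BFKO] for the return times theorem.

This makes the joining bi-Hölder in the transversal direction. The homology classes of close returns then produce the matrix $A$, and a second comparison of orbits matches the singularities.

**Plan of the paper.** Section 2 contains definitions and upper bounds for ergodic integrals. Section 3 contains the criterion that replaces Ratner's property. Theorem 1 is proved in Section 4, Theorem 2 in Section 5, and the corollaries in Section 6.

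## 2. Definitions and notations

We write $N^{o(1)}$ for a quantity bounded by $C_\varepsilon N^\varepsilon$ for every $\varepsilon>0$, and $N^{-o(1)}$ for the reciprocal of such a quantity. Constants may depend on the flows and on the sets fixed so far. Primes refer to the second flow.

### 2.1 Time changes of flows

Put $M=\mathbb T^n$, $d=n-1$ and $E=\alpha^\perp$, and write $x=x^\parallel\alpha+x^\perp$ with $x^\perp\in E$. We identify functions on $M$ with periodic functions on $\mathbb R^n$, and put $\Gamma=\Sigma+\mathbb Z^n$. Let
$$S_sf(x)=\int_0^sf(x+\sigma\alpha)\,d\sigma .$$
We call $f$ a *coboundary* if there is a measurable $\xi$ with $S_sf(x)=\xi(x+s\alpha)-\xi(x)$ for every $s$ and almost every $x$. The time change of $(T_t)$ along $\phi>0$ is generated by $\alpha/(\phi\tau)$. Two functions $\phi_1,\phi_2$ are *cohomologous* for $(T_t)$ exactly when $(\phi_1-\phi_2)\tau$ is a coboundary.

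Off $\Sigma$ we have $T_tx=x+s(x,t)\alpha$, where $S_{s(x,t)}\tau(x)=t$. Hence, if the segments involved avoid $\Gamma$,
$$T_{t+D}(x+u)=T_tx+u,\qquad D=S_s\tau(x+u)-S_s\tau(x),\quad s=s(x,t). \tag{2.1}$$

**Lemma 2.1.** *The map $T_t$ is Lipschitz with constant $O(1+|t|^{\gamma/(\gamma-1)})$.*

*Proof.* We have $|\nabla\tau|\le C\tau^{1+1/\gamma}$. Therefore
$$|\nabla_xs(x,t)|\le \frac{C}{\tau(T_tx)}\Big|\int_0^t\tau(T_{t'}x)^{1/\gamma}dt'\Big|,$$
and $\tau^{1-1/\gamma}$ has bounded derivative along the flow. The second fact gives $\tau(T_{t'}x)^{1/\gamma}\le C\tau(T_tx)^{1/\gamma}+C|t|^{1/(\gamma-1)}$ for $t'$ between $0$ and $t$. As $\tau$ is bounded below, the claim follows. ∎

### 2.2 Joinings, singular functions

A *joining* of two flows is a probability measure on the product space that is invariant under the diagonal flow and has the given marginals. Ergodic flows are *disjoint* if the product is their only ergodic joining. A flow is *2-fold simple* if every other ergodic self-joining is the graph of an automorphism. It has *2-fold minimal self-joinings* if, in addition, these automorphisms are the maps $T_t$.

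A function $f$ is *of order $k\geq0$* on a discrete set $\Gamma\subset\mathbb R^n$ if $f=\sum_{a\in\Gamma}f_a(\cdot-a)$, where the $f_a$ are smooth off $0$, vanish outside a fixed ball, and satisfy $|D^jf_a(x)|\le C_j|x|^{-k-j}$ uniformly in $a$. A partition of unity shows that $\tau$ is of order $\gamma$ on $\Gamma$. We fix a smooth cut-off $\chi$ with small support, equal to $1$ near $0$.

For $\zeta\in E\setminus\{0\}$ let $\mathcal Lf(\zeta)=\int_{\mathbb R}f(\zeta+s\alpha)\,ds$. The *profile* of $\tau$ at $a$ is $g_a=\mathcal L\tau_a$. It is smooth, positive and homogeneous of degree $1-\gamma$.

**Lemma 2.2.**

(i) *If $g\not\equiv0$ is smooth on $E\setminus\{0\}$ and homogeneous of negative degree, then $\partial_eg\not\equiv0$ for every $e\in E\setminus\{0\}$.*

(ii) *Let $f$ be smooth on $\mathbb R^n\setminus\{0\}$ and homogeneous of degree $-k$. Assume that $k>1$, or that $k=1$ and $f$ vanishes on $\mathbb R\alpha$. If $\mathcal Lf=0$, then $f=\partial_\alpha H$, where $H$ is smooth on $\mathbb R^n\setminus\{0\}$ and homogeneous of degree $1-k$.*

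*Proof.* (i) Every point starts a ray in direction $e$ or $-e$ that avoids $0$, and $g$ tends to $0$ along it.

(ii) The functions $-\int_0^\infty f(x+s\alpha)ds$ and $\int_{-\infty}^0f(x+s\alpha)ds$ are smooth off the negative and the positive half of $\mathbb R\alpha$, respectively. They agree off $\mathbb R\alpha$, so together they define $H$. ∎

### 2.3 Diophantine lemmas

For $N\ge1$ define the norm *at scale $N$* by
$$\|x\|_N=\max\big(N^{-1}|x^\parallel|,\;N^{1/d}|x^\perp|\big).$$
The volume of its unit ball does not depend on $N$. For $N\le N'$, the ratio $\|x\|_N/\|x\|_{N'}$ lies between $N/N'$ and $N'/N$.

**Definition 2.3.** The pair $(\alpha,\Gamma)$ satisfies **(D)** if there is $c>0$ with the following property. For every $\varepsilon>0$ and all large $t_0$, the set of $t\in[t_0,(1+\varepsilon)t_0]$ for which $\Gamma$ is $c$-separated at scale $e^t$ has measure at least $0.9\,\varepsilon t_0$.

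The condition is preserved by translating $\Gamma$, by rescaling $\alpha$, and by applying a linear isomorphism to both. Indeed, these operations change the norms by bounded factors.

**Lemma 2.4.** *For every finite $\Sigma$, condition (D) holds for almost every $\alpha$.*

*Proof.* Let $\alpha=(1,\omega)$ with $\omega\in\mathbb R^d$. Put $u_\omega(x_0,x')=(x_0,x'-x_0\omega)$ and $a_t=\mathrm{diag}(e^{-t},e^{t/d},\dots,e^{t/d})$. Then $\|x\|_{e^t}$ is comparable to $|a_tu_\omega x|$, uniformly in $t\ge0$.

We use [Shi, Theorem 1.1] in the space of unimodular affine lattices. It says that for every $v\in\mathbb R^n$ and almost every $\omega$, the trajectory $a_tu_\omega(\mathbb Z^n+v)$ equidistributes with respect to the homogeneous probability measure on the closure of $SL_n(\mathbb R)(\mathbb Z^n+v)$.

If $v\notin\mathbb Z^n$, this measure gives no mass to the closed orbit of lattices containing $0$. So for every $v$, the measure of the affine lattices having a non-zero point of length at most $c$ tends to $0$ with $c$. Apply this to the finitely many $v\in\Sigma-\Sigma$. Convergence of averages over $[0,t_0]$ implies convergence over $[t_0,(1+\varepsilon)t_0]$, which gives (D). ∎

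From now on we assume (D).

**Lemma 2.5.** *The set $\Gamma$ is $N^{-o(1)}$-separated at every scale $N$. For distinct $a,a'\in\Gamma$ and non-zero $\nu\in\mathbb Z^n$,*
$$|(a-a')^\perp|\ge|a-a'|^{-1/d-o(1)},\qquad|\nu\cdot\alpha|\ge|\nu|^{-d-o(1)}. \tag{2.2}$$
*Let $\Lambda\subset\mathbb Z^n$ have finite index and let $c'>0$. There is $c''>0$ such that, for every $\varepsilon>0$ and large $N$,*
$$\#\{w\in\Lambda:\ w^\perp\in B,\ w^\parallel\in I\}\ge c''|I|/N \tag{2.3}$$
*for all balls $B\subset E$ of radius $c'N^{-1/d}$ and all intervals $I$ with $|I|\ge N^{1+\varepsilon}$.*

*Proof.* For large $N$, the interval $[N,N^{1+\varepsilon}]$ contains a scale at which $\Gamma$ is $c$-separated. This gives the first claim. Taking $N=|a-a'|^{1+\varepsilon}$ gives the first inequality in (2.2).

By Minkowski's second theorem, there are $n$ independent vectors $w\in\Lambda$ with $\|w\|_N\le N^{o(1)}$. One of them satisfies
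$$1\le|\nu\cdot w|\le N^{o(1)}\big(N|\nu\cdot\alpha|+|\nu|N^{-1/d}\big).$$
Taking $N=|\nu|^{d+\varepsilon}$ gives the second inequality.

Finally, at scale $N^{1+\varepsilon/2}$ the lattice $\Lambda$ has a fundamental domain of diameter $N^{o(1)}$. This is negligible compared with every side of $B\times I$, so (2.3) follows by comparing volumes. ∎

**Lemma 2.6.** *Suppose that $|s|\le N$ and that the segment from $x$ to $x+s\alpha$ stays at distance at least $N^{-1/d-o(1)}$ from $\Gamma$. Then*
$$|S_s\tau(x)-s|\le N^{(\gamma-1)/d+o(1)},\qquad|S_sD^i\tau(x)|\le N^{(\gamma-1+i)/d+o(1)}\quad(i=1,2).$$
*Moreover, every periodic function of order $0$ with mean zero equals $\partial_\alpha\xi$ for a continuous periodic $\xi$.*

*Proof.* Let $f$ be periodic of order $k$. Write $f=\sum_{j\ge0}f_j$, where $f_j$ is smooth, is supported at distance comparable to $2^{-j}$ from $\Gamma$, and satisfies $|D^if_j|\le C_i2^{j(k+i)}$. Then for every $m$,
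$$|\hat f_j(\nu)|\le C_m2^{j(k-n)}(1+2^{-j}|\nu|)^{-m}.$$
By (2.2), the numbers $\nu\cdot\alpha$ with $|\nu|\le K$ are $K^{-d-o(1)}$-separated. Hence $\sum_{0<|\nu|\le K}|\nu\cdot\alpha|^{-1}\le K^{d+o(1)}$. Solving in Fourier series, we get
$$f_j-\int f_j=\partial_\alpha\xi_j,\qquad\|D^i\xi_j\|_\infty\le2^{j(k-1+i+o(1))}.$$

For $k=0$ the series $\sum\xi_j$ converges uniformly, which proves the last claim. For $f=\tau$, only the terms with $j\le J$ meet the segment, where $2^J=N^{1/d+o(1)}$. The remaining terms have total mean $O(2^{-J(n-\gamma)})$, and $N\cdot N^{-(n-\gamma)/d}=N^{(\gamma-1)/d}$. Summing over $j\le J$ gives the estimates. ∎

Call a compact set $X\subset M\setminus\Sigma$ *regular* if
$$\operatorname{dist}(x+[-N,N]\alpha,\Gamma)\ge N^{-1/d-o(1)}\quad\text{uniformly in }x\in X.$$
The set of $x$ for which this distance is below $N^{-1/d-\varepsilon}$ has Lebesgue measure $O(N^{-d\varepsilon})$. By the Borel–Cantelli lemma along dyadic $N$ and Egorov's theorem, there are regular sets of measure arbitrarily close to $1$. On a regular set,
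$$s(x,t)=t+O(|t|^{(\gamma-1)/d+o(1)}),\qquad\text{where }(\gamma-1)/d<1. \tag{2.4}$$

**Lemma 2.7.** *There is $b_0>0$ such that, for $x$ in a regular set, $\ell\geq1$ and Lipschitz $\Psi$,*
$$\Big|\frac1\ell\int_0^\ell\Psi(T_tx)\,dt-\int\Psi\,d\mu\Big|\le C\|\Psi\|_{\rm Lip}\,\ell^{-b_0}.$$

*Proof.* By (2.2) and mollification, there is $b_1>0$ with $|S_sf-s\int f|\le C\|f\|_{\rm Lip}s^{1-b_1}$ for Lipschitz $f$.

Let $\tau^\delta\le\tau$ be $\tau$ cut off at distance $\delta$ from $\Gamma$. Then $\|\tau^\delta\|_{\rm Lip}=O(\delta^{-\gamma-1})$ and $\int(\tau-\tau^\delta)=O(\delta^{n-\gamma})$. With $s=s(x,\ell)$, the integral in the statement equals $S_s(\Psi\tau)(x)$. It differs from $S_s(\Psi\tau^\delta)(x)$ by at most $\|\Psi\|_\infty(\ell-S_s\tau^\delta(x))$.

Apply the first estimate to $\Psi\tau^\delta$ and to $\tau^\delta$, use (2.4), and take $\delta$ to be a small negative power of $\ell$. ∎

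## 3. Joining criterion

In this section $(T_t)$ is any continuous flow on a compact metric space $M$, preserving a probability measure $\mu$, with the following property.

**(E)** There are $b\in(0,1/3)$ and sets $X\subset M$ of measure arbitrarily close to $1$ such that, for every $\Psi\in C(M\times M)$,
$$\frac1\ell\int_0^\ell\Psi(T_tx,T_{t+q}x)\,dt\longrightarrow\int\Psi\,d(\mu\otimes\mu)\qquad\text{as }|q|\to\infty,$$
uniformly in $x\in X$ and in all $\ell$ with $|q|\le\ell^{3b}$.

Let $\rho$ be a joining of $(T_t)$ with any flow $(T'_t)$. For $z=(x,y)$ write $z_t=(T_tx,T'_ty)$. Fix a real $F\in C(M)$ with $|F|\le1$ and $\int F\,d\mu=0$. For real $G\in L^2(\rho)$ put
$$\mathcal A_\ell^qG(z)=\frac1\ell\int_0^\ell F(T_{t+q}x)\,G(z_t)\,dt .$$

**Proposition 3.1.** *For every bounded $G$ and $\rho$-almost every $z$,*
$$\lim_{j\to\infty}\ \sup\big\{|\mathcal A_\ell^qG(z)|:\ j\le|q|\le\ell^b\big\}=0 .$$

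*Proof.* **Independent points.** Define the continuous function
$$\Psi_\ell(x,\tilde x)=\sup_{|q|\le\ell^b}\Big|\frac1\ell\int_0^\ell F(T_{t+q}x)F(T_t\tilde x)\,dt\Big|.$$
We claim that $\Psi_\ell\to0$ almost everywhere for $\mu\otimes\mu$. Fix $\eta>0$ and $X$ as in (E). Let $\Omega_\ell$ be the set of $(x,\tilde x)$ with $x\in X$ and $\Psi_\ell(x,\tilde x)>\eta$.

Suppose that $(T_{a_i}x,\tilde x)\in\Omega_\ell$ for some $3\ell^b$-separated numbers $a_1,\dots,a_k\in[0,\ell^{2b}]$. Then there are $q_i$ with $|q_i-a_i|\le\ell^b$ such that each function $t\mapsto F(T_{t+q_i}x)$ has correlation of modulus greater than $\eta$ with $t\mapsto F(T_t\tilde x)$ on $[0,\ell]$.

By (E) applied at $T_{a_i}x$, the pairwise correlations of these $k$ functions are $o(1)$. Here we shift the interval of integration by at most $\ell^b=o(\ell)$. Summing the functions with suitable signs gives $(k\eta)^2\le k+k^2o(1)$. So $k\le2\eta^{-2}$ for large $\ell$.

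Thus the set of $a\in[0,\ell^{2b}]$ with $(T_ax,\tilde x)\in\Omega_\ell$ has measure at most $12\eta^{-2}\ell^b$. Integrating over $(x,\tilde x)$, we get $\mu\otimes\mu(\Omega_\ell)\le12\eta^{-2}\ell^{-b}$. The Borel–Cantelli lemma along $\ell=(1+\eta)^m$ now gives $\limsup\Psi_\ell\le3\eta$ almost everywhere on $X\times M$. This proves the claim.

**Construction of layers.** Suppose that the proposition fails. Then there are $\eta>0$, a set $X$ as in (E), and sets $B_j\subset\{x\in X\}$ with $\rho(B_j)\ge\eta$, with the following property. On $B_j$ there are measurable functions $\ell_j$, $q_j$ and $\epsilon_j=\pm1$, each taking finitely many values, such that
$$j\le|q_j|\le\ell_j^b,\qquad\epsilon_j\,\mathcal A_{\ell_j}^{q_j}G\ge\eta .$$
By the maximal ergodic inequality, the functional $f\mapsto\int_{B_j}\epsilon_j\mathcal A^{q_j}_{\ell_j}f\,d\rho$ has norm at most $2$ on $L^2(\rho)$. It is represented by the bounded function
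$$H_j(z)=\int_0^\infty\Big[\mathbf 1_{B_j}\mathbf 1_{\{a\le\ell_j\}}\frac{\epsilon_j}{\ell_j}\Big](z_{-a})\;F\big(T_{q_j(z_{-a})}x\big)\,da .$$
So $\|H_j\|_2\le2$ and $\langle H_j,G\rangle\ge\eta^2$.

**Orthogonality of layers.** Let $\Psi_i^*$ be the maximum of $\Psi_\ell$ over the finitely many values $\ell$ of $\ell_i$. Insert the formula for $H_i$ into $\mathcal A_\ell^qH_i$, and replace $t$ by $t+a$. For each fixed $t$, the integral over $a$ is one of the averages that define $\Psi_i^*$. Hence
$$|\mathcal A_\ell^qH_i(z)|\le\frac1\ell\int_0^\ell\Psi_i^*(T_tx,T_{t+q}x)\,dt+O_i(1/\ell).$$
Use this with $\ell=\ell_j(z)$ and $q=q_j(z)$ for $z\in B_j$. By (E),
$$\limsup_{j\to\infty}|\langle H_j,H_i\rangle|\le\int\Psi_i^*\,d(\mu\otimes\mu).$$
The right side tends to $0$ as $i\to\infty$, by the first step and because $\ell_i\ge i^{1/b}$.

Let $H$ be a weak limit point of $(H_j)$. Then $\langle H,H_i\rangle\to0$, so $\|H\|_2=0$. This contradicts $\langle H,G\rangle\ge\eta^2$. ∎

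## 4. Proof of Theorem 1

We first prove a lower bound for ergodic integrals. It is used three times: for mixing, for the Hölder estimate, and for matching the singularities.

### 4.1 A lower bound for ergodic integrals

In this subsection $\alpha$ is fixed. The function $\tau$ has singularities of degree $\gamma$ on $\Gamma$. The function $\tau'$ either has singularities of the same degree on $\Gamma'$, or is zero, with $\Gamma'=\emptyset$. Both are periodic under a subgroup $\Lambda\subset\mathbb Z^n$ of finite index, and both $(\alpha,\Gamma)$ and $(\alpha,\Gamma')$ satisfy (D).

A *matching* is a bijection $\pi:\Gamma\to\Gamma'$ with $g'_{\pi(a)}=g_a$ for all $a$. We write $v_a=\pi(a)-a$ and
$$\delta_1(N)=N^{-1}\sup_a|v_a^\parallel|,\qquad\delta_2(N)=N^{1/d}\sup_a|v_a^\perp| .$$
The *size* of $\pi$ at scale $N$ is $\max(\delta_1(N),\delta_2(N))$.

**Proposition 4.1.** *There is $\kappa>0$ such that the following holds for every small $\varepsilon>0$ and every $R\ge R(\varepsilon)$. Suppose that no matching has size at most $R^{-\varepsilon/100}$ at scale $R$. Let $\psi=\partial_e(\tau-\tau')$, where $e\in E$ is a unit vector. Then*
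$$\big|\{s\in[0,U]:\ |S_s\psi(x)-\lambda|\ge R^{\gamma/d-(\gamma+3)\varepsilon}\}\big|\ge\kappa U$$
*for all $U\ge R^{1-\varepsilon/10}$, all $\lambda\in\mathbb R$, and all $x$ with $x+\mathbb R\alpha$ disjoint from $\Gamma\cup\Gamma'$. The constants $\kappa$ and $R(\varepsilon)$ do not change when $\tau'$ is translated.*

We isolate one singularity by taking finite differences. Given $\eta>0$ and a large $N$, put $r=N^{-1/d}$ and $L=\eta N/8$. Take $h\in E$ with $\eta r/(32n)\le|h|\le\eta r/(16n)$. For $\zeta\in E$ with $|\zeta|\le|h|/4$ and $\sigma\in[L/4,3L/4]$, define
$$\Delta f(x)=\sum_{j=0}^n(-1)^j\binom njf(x+jh),\qquad\mathcal I_f(\zeta,\sigma)=\int_{-\sigma}^{L-\sigma}\Delta f(\zeta+s\alpha)\,ds .$$

**Lemma 4.2.** *Let $f$ be of order $k>0$ on a set that is $\eta$-separated at scale $N$ and has no point with $\|a\|_N<\eta/2$. Then $\mathcal I_f=O(r^{1-k})$, and the mean over $\sigma$ of $|\mathcal I_{\partial_\alpha f}|$ is $O(r^{1-k}/N)$.*

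*Proof.* Both claims follow from
$$\int_{-L}^L|\Delta f(\zeta+s\alpha)|\,ds=O(r^{1-k}),$$
because $\mathcal I_{\partial_\alpha f}=\Delta f(\zeta+(L-\sigma)\alpha)-\Delta f(\zeta-\sigma\alpha)$.

Only points with $|a^\parallel|\le L+O(1)$ contribute to this integral. They satisfy $|a^\perp|\ge\eta r/2$, while $|\zeta|+n|h|\le\eta r/8$. So the term at $a$ contributes $O(r^n|a^\perp|^{1-k-n})$. By separation, $O(m^d)$ of these points have $|a^\perp|\le mr$. Since $k-1+n>d$, the sum is $O(r^{1-k})$. ∎

Now consider a single term $f=f_v(\cdot-v)$ of order $k>1$, with $|v^\parallel|\le L/8$ and $|v^\perp|\le|h|/4$. The interval of integration covers its support, so
$$\mathcal I_f=\Delta\mathcal Lf_v(\zeta-v^\perp)=\mathcal Lf_v(\zeta-v^\perp)+O(r^{1-k}),\qquad\mathcal I_{\partial_\alpha f}=0. \tag{4.1}$$
Note also that $\mathcal Lf_v(\zeta)=O(|\zeta|^{1-k})$.

*Proof of Proposition 4.1.* Call a scale *good* if $\Gamma$ and $\Gamma'$ are both $c$-separated at that scale. Let $c_2\ll c$ be a constant, to be chosen below. At a good scale $N$, exactly one of the following cases occurs.

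(a) Some point of one of the two sets is at $\|\cdot\|_N$-distance at least $c_2$ from the other set.

Otherwise the nearest point map is a $\Lambda$-equivariant bijection $\pi:\Gamma\to\Gamma'$ with $\|v_a\|_N<c_2$, and:

(b) $\pi$ is not a matching; or

(c) $\pi$ is a matching and $\delta_1(N)\le\delta_2(N)$; or

(d) $\pi$ is a matching and $\delta_2(N)<\delta_1(N)$.

**Choice of the scale.** We claim that some good $N\in[R^{1-\varepsilon},R^{1-\varepsilon/5}]$ is not in case (d). Suppose otherwise, and let $\mathcal G$ be the set of logarithms of the good scales in this range. By (D), $|\mathcal G|\ge0.64\,\varepsilon\log R$.

Let $\pi$ be a matching that occurs at one of these scales. Then $\delta_1(R)\le R^{-\varepsilon/5}$, so the hypothesis gives $\delta_2(R)>R^{-\varepsilon/100}$. Put
$$I_\pi=\{\log N:\ \delta_2<\delta_1<c_2\},\qquad I'_\pi=\{\log N:\ \delta_1\le\delta_2<c_2\}.$$
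Since $\delta_1$ is proportional to $N^{-1}$ and $\delta_2$ to $N^{1/d}$, these are adjacent intervals and $|I'_\pi|=d|I_\pi|$. Also
$$I'_\pi\subset[(1-\varepsilon)\log R,\ (1+d\varepsilon/100)\log R].$$

At a good scale in $I_\pi\cup I'_\pi$, the nearest point map is $\pi$. Hence $I'_\pi$ misses $\mathcal G$. For the same reason, a different matching can occur later only after the end of $I'_\pi$. So the intervals $I'_\pi$ are pairwise disjoint. The intervals $I_\pi$ cover $\mathcal G$, and therefore
$$(1+d)|\mathcal G|\le|\mathcal G|+\sum_\pi|I'_\pi|\le(1+d/100)\,\varepsilon\log R .$$
This is impossible, which proves the claim. Fix such an $N$.

**Detection of a singularity.** We claim that, for a suitable origin and a suitable $\eta$, there is a ball $B\subset E$ of radius $c_3r$ such that for every $\zeta\in B$
$$|\mathcal I_\psi(\zeta,\sigma)|\ge c_3R^{-2\varepsilon}r^{-\gamma}\quad\text{for at least half of the }\sigma. \tag{4.2}$$
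Here $c_3>0$ is a constant and $h$ is any vector in the range allowed above.

Consider the functions $\partial_eg_a$, $\partial_eg'_{a'}$ and $\partial_{e'}\partial_eg_a$, and also $\partial_e(g_a-g'_{a'})$ when $g_a\neq g'_{a'}$. Here $e,e'$ are unit vectors. By Lemma 2.2(i) and compactness, there is $c_4\in(0,1/2)$ such that each of them has modulus at least $c_4$ on some ball of radius $c_4$ centred on the unit sphere of $E$. In each case below, $B$ is such a ball for the main term, scaled by $c_1r$.

In cases (b) and (c) we take $\eta=c/2$. We choose $c_1$ small, and then $c_2\le c_1^{\gamma+2}$. The implied constants do not depend on $c_1$ or $c_2$ unless indicated.

*Case (b).* Put the origin at a point of $\Gamma$ with $g_0\ne g'_{\pi(0)}$. By Lemma 4.2 and (4.1),
$$\mathcal I_\psi=\partial_eg_0(\zeta)-\partial_eg'_{\pi(0)}(\zeta-v_0^\perp)+O(|\zeta|^{-\gamma_1})+O(r^{-\gamma}).$$
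For large $N$ this equals $\partial_e(g_0-g'_{\pi(0)})(\zeta)+O(r^{-\gamma})$. The main term has modulus at least $c_4(c_1r)^{-\gamma}$, which gives (4.2).

*Case (c).* Write $\delta_i=\delta_i(N)$. The hypothesis at scale $R$ gives $\delta_2\ge R^{-2\varepsilon}$. Put the origin at a point of $\Gamma$ with $|v_0^\perp|=\delta_2r$, and let $\varphi_a=\chi\tau_a$. Since the profiles match, Lemma 2.2(ii) gives
$$\tau-\tau'=\sum_{a\in\Gamma}\big[\varphi_a(\cdot-a)-\varphi_a(\cdot-a-v_a)\big]+\partial_\alpha H+f+f' .$$
Here $H$ is of order $\gamma-1$ on $\Gamma'$, and $f,f'$ are of order $\gamma_1$ on $\Gamma,\Gamma'$. By Lemma 4.2 and (4.1), the last three terms contribute to $\mathcal I_\psi$ a quantity whose modulus has mean
$$O(r^{1-\gamma}/N)+O_{c_1}(r^{-\gamma_1})=o(\delta_2r^{-\gamma})$$
over $\sigma$, provided $\varepsilon$ is small.

For $a\ne0$, the bracket equals $\int_0^1\partial_{v_a}\varphi_a(\cdot-a-tv_a)\,dt$. For each $t$, the points $a+tv_a$, $a\neq0$, satisfy the hypotheses of Lemma 4.2. Split $v_a=v_a^\perp+v_a^\parallel\alpha$ and apply $\partial_e$.

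- The transversal parts sum to $\delta_2r$ times a function of order $\gamma+2$. They contribute $O(\delta_2r^{-\gamma})$.
- The parallel parts sum to $\delta_1N$ times $\partial_\alpha$ of a function of order $\gamma+1$. They contribute $O(\delta_1r^{-\gamma})$ in the mean over $\sigma$, and $\delta_1\le\delta_2$.

Finally, $\mathcal L\varphi_0-g_0$ is smooth near $0$. So the term $a=0$ contributes
$$\Delta\partial_e\mathcal L\varphi_0(\zeta)-\Delta\partial_e\mathcal L\varphi_0(\zeta-v_0^\perp)=\partial_{v_0^\perp}\partial_eg_0(\zeta)+O(\delta_2^2r^2|\zeta|^{-\gamma-2})+O(\delta_2r^{-\gamma}).$$
The main term has modulus at least $c_4c_1^{-\gamma-1}\delta_2r^{-\gamma}$. The total error has mean $O(\delta_2r^{-\gamma})$. Markov's inequality gives (4.2).

*Case (a).* Now $c_2$ is fixed, and we take $\eta=c_2$. Put the origin at the isolated point, and let $g$ be its profile. Then $\mathcal I_\psi=\pm\partial_eg(\zeta)+O(|\zeta|^{-\gamma_1})+O_{c_2}(r^{-\gamma})$. A new, smaller choice of $c_1$ gives (4.2).

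**Conclusion.** We have $U\ge N^{1+\varepsilon/10}$. By (2.3), we can take $h=w^\perp$ for some $w\in\Lambda$ with $|w^\parallel|\le N^{1+\varepsilon/20}=o(U)$. Then $h\equiv-w^\parallel\alpha$ modulo $\Lambda$. So whenever $x+s\alpha\in\zeta-\sigma\alpha+\Lambda$,
$$\mathcal I_\psi(\zeta,\sigma)=\sum_{j=0}^n(-1)^j\binom nj\big[S_{s-jw^\parallel+L}\psi(x)-S_{s-jw^\parallel}\psi(x)\big].$$

By (2.3), the segment $x+[0,U]\alpha$ crosses at least a constant times $U/N$ of the $\Lambda$-translates of the tube $B-[L/4,3L/4]\alpha$. These translates are disjoint. So (4.2) applies for a set of $s\in[0,U]$ of measure at least $\kappa_1U$, where $\kappa_1>0$ is a constant.

For each such $s$, one of the $2n+2$ integrals in the last display differs from $\lambda$ by at least
$$2^{-n-1}c_3R^{-2\varepsilon}N^{\gamma/d}\ge R^{\gamma/d-(\gamma+3)\varepsilon}.$$
The proposition follows with $\kappa=\kappa_1/(4n+4)$. ∎

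### 4.2 Mixing

**Proposition 4.3.** *A singular flow satisfying (D) is mixing and has property (E).*

*Proof.* Fix a unit vector $e\in E$ and a regular set $X$. Put $V_t=S_t\partial_e\tau$ and $X_t=X\cap(X-t\alpha)$.

**Size of $V_t$.** We show that for every $\varepsilon>0$,
$$\mathrm{Leb}\{|V_t|<t^{\gamma/d-\varepsilon}\}\to0\qquad(t\to\infty). \tag{4.3}$$
Take $\tau'=\tau(\cdot+t\alpha)$ and $R=t$ in Proposition 4.1, so that $V_t(x+s\alpha)=V_t(x)-S_s\psi(x)$. A matching of size at most $t^{-\varepsilon/100}$ would give distinct $a,a'\in\Gamma$ with $|a-a'|=O(t)$ and $|(a-a')^\perp|\le t^{-1/d-\varepsilon/100}$. This contradicts (2.2), so the proposition applies for every small $\varepsilon$.

Let $\varepsilon_1$ be small and $\varepsilon_{i+1}=\varepsilon_i/(50d)$. Put
$$Z_i=\{|V_t|<t^{\gamma/d-(\gamma+3)\varepsilon_i}\},\qquad U_i=t^{1-\varepsilon_i/10}.$$
By Proposition 4.1, almost every segment $x+[0,U_i]\alpha$ spends a proportion at most $1-\kappa$ of its time in $Z_i$.

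If the segment meets $Z_i\cap X_t$, then $V_t$ varies along it by at most $U_i^{\gamma/d+o(1)}$, by Lemma 2.6. In that case $x\in Z_{i+1}$ for large $t$. Integrating over $x$, we get
$$\mathrm{Leb}(Z_i)\le(1-\kappa)\,\mathrm{Leb}(Z_{i+1})+2\,\mathrm{Leb}(X^c).$$
Iterating gives $\limsup_t\mathrm{Leb}(Z_1)\le2\,\mathrm{Leb}(X^c)/\kappa$. Since $X$ and $\varepsilon_1$ are arbitrary, (4.3) follows.

**Shearing.** This step is Kochergin's mechanism [Koc]. Let $\varepsilon$ be small, and let $x\in X_t$ satisfy $|V_t(x)|\ge t^{\gamma/d-\varepsilon}$. Put $s=s(x,t)$ and $J=S_s\partial_e\tau(x)$. By (2.4) and Lemma 2.6 at $x+t\alpha$, we have $J=(1+o(1))V_t(x)$.

Let $\delta=t^{-\gamma/d+2\varepsilon}$ and $0\le\sigma\le\delta$. Since $\gamma>1$, Lemma 2.6 also applies at $x+\sigma e$, and gives
$$S_s\tau(x+\sigma e)-S_s\tau(x)=\sigma J+O(\delta^2t^{(\gamma+1)/d+o(1)})=\sigma J+o(1).$$
Also $t^\varepsilon/2\le\delta|J|\le t^{3\varepsilon}$. By (2.1) and Lemma 2.1, the point $T_t(x+\sigma e)$ is $o(1)$-close to $T_{-\sigma J}T_tx$.

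Let $F$ be continuous with $\int F\,d\mu=0$. Then $\delta^{-1}\int_0^\delta F(T_t(x+\sigma e))\,d\sigma$ is, up to $o(1)$, an ergodic average of $F$ of length at least $t^\varepsilon/2$ starting at $T_tx$. By (4.3), the ergodic theorem and invariance of $\mu$, it tends to $0$ in measure.

For bounded $G$, translation is continuous at $G\tau\in L^1(dx)$. Hence
$$\int F\circ T_t\cdot G\,d\mu=\int\Big(\frac1\delta\int_0^\delta F(T_t(x+\sigma e))\,d\sigma\Big)G(x)\,d\mu(x)+o(1)\longrightarrow0 .$$

**Property (E).** It suffices to treat Lipschitz $\Psi$. Apply Lemma 2.7 to $x\mapsto\Psi(x,T_qx)$, whose Lipschitz norm is $O(|q|^{\gamma/(\gamma-1)})$, and then use mixing. Any $b<1/3$ with $3b\gamma/(\gamma-1)<b_0$ works. ∎

### 4.3 Nearby points of a joining

From now on, $\rho\neq\mu\otimes\mu'$ is an ergodic joining as in Theorem 1. We say that $\tilde z$ is a *neighbour* of $z=(x,y)$ with *displacement* $(u,v)\in E\times E'$ if
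$$\tilde z=\big(T_{t_1}(x+u),\ T'_{t_2}(y+v)\big)\quad\text{with }|t_1|,|t_2|\le1 .$$

**Proposition 4.4.** *There is $\varepsilon_0>0$ with the following property. For every $\kappa>0$ there are compact sets $K$ of $\rho$-measure arbitrarily close to $1$, with regular projections, and constants $q_0,R_0$ depending on $K$, such that the following holds. Let $R\ge R_0$, and let $z=(x,y)\in K$ have a neighbour in $K$ with*
$$|u|\le R^{-\gamma/d+\varepsilon_0},\qquad|v|\le R^{-\gamma'/d'+\varepsilon_0}.$$
*Then, for all $t\in[0,R]$ outside a set of measure at most $\kappa R/2$,*
$$|S_t\partial_u\tau(x)-S'_t\partial_v\tau'(y)|\le q_0. \tag{4.4}$$

*Proof.* **Definition of $K$.** Choose continuous $F$ on $M$ and $G$ on $M'$, bounded by $1$, with $\int F\,d\mu=0$ and $\eta:=\int F(x)G(y)\,d\rho>0$. By the ergodic theorem, Propositions 3.1 and 4.3, and Egorov's theorem, there is a compact set $K_0$, with regular projections and of measure greater than $1-\kappa/8$ and as close to $1$ as we wish, on which
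$$\mathcal A^0_\ell G\ge3\eta/4\quad(\ell\ge\ell_0),\qquad|\mathcal A_\ell^qG|<\eta/2\quad(q_0-2\le|q|\le\ell^b).$$
Let $K\subset K_0$ be a compact set of almost the same measure whose points satisfy $|\{t\in[0,R]:z_t\notin K_0\}|\le\kappa R/4$ for all large $R$.

**Main estimates.** Let $\tilde z\in K$ be the neighbour. We prove (4.4) at every $t\in[0,R]$ for which $z_t,\tilde z_t\in K_0$. Put
$$\ell=R^{1/2},\qquad a=S_t\partial_u\tau(x),\qquad a'=S'_t\partial_v\tau'(y).$$
By Lemma 2.6, $|a|,|a'|\le R^{\varepsilon_0+o(1)}$.

Fix $\beta<1$ larger than $1/2$, $(\gamma-1)/d$ and $(\gamma'-1)/d'$. Let $0\le t'\le\ell$ and $s=s(x,t+t')$. By (2.4), both $s$ and $t$ lie within $O(R^\beta)$ of $s(x,t)$. Apply Lemma 2.6 at $x$ to the second derivative, and at $T_tx$ to the first. For small $\varepsilon_0$ this gives
$$S_s\tau(x+u)-S_s\tau(x)=a+O(|u|^2R^{(\gamma+1)/d+o(1)})+O(|u|R^{\beta\gamma/d+o(1)})=a+o(1).$$
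The same holds for the second flow, with $a'$ in place of $a$.

Put $q=a'-a+t_1-t_2$. By (2.1),
$$\tilde z_{t+t'+a'-t_2}=\big(T_{q+o(1)}(T_{t+t'}x+u),\ T'_{o(1)}(T'_{t+t'}y+v)\big).$$
For small $\varepsilon_0$, Lemma 2.1 shows that this point is $o(1)$-close to $(T_{t+t'+q}x,\,T'_{t+t'}y)$. Average $F(x)G(y)$ over $t'$. Since $|a'|=o(\ell)$, we obtain
$$\mathcal A_\ell^qG(z_t)=\mathcal A_\ell^0G(\tilde z_t)+o(1)>\eta/2 .$$
If $\varepsilon_0<b/2$, then $|q|\le\ell^b$. Hence $|q|<q_0-2$, which gives (4.4). ∎

Let $\kappa$ be the smaller of the constants that Proposition 4.1 gives for the pairs $(\tau,0)$ and $(\tau',0)$. Fix a corresponding set $K$.

**Lemma 4.5.** *For every $\eta\in(0,1)$ there is $\delta>0$ such that neighbours in $K$ with $|u|,|v|\le\delta$ satisfy*
$$|u|^{d/\gamma}\le|v|^{(1-\eta)d'/\gamma'},\qquad|v|^{d'/\gamma'}\le|u|^{(1-\eta)d/\gamma}.$$

*Proof.* Suppose that the first inequality fails, so that $u\ne0$. Take $\varepsilon\le\varepsilon_0$ small in terms of $\eta$, and define $R$ by $|u|=R^{-\gamma/d+\varepsilon}$. Then $|v|^{d'/\gamma'}\le R^{-1-\eta/2}$. So $S'_t\partial_v\tau'(y)=o(1)$ on $[0,R]$, by Lemma 2.6.

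By Proposition 4.4, $|S_t\partial_u\tau(x)|\le q_0+1$ outside a set of measure $\kappa R/2$. Now apply Proposition 4.1 to $(\tau,0)$, with $\varepsilon/(2\gamma+6)$ in place of $\varepsilon$. It gives $|S_t\partial_u\tau(x)|\ge R^{\varepsilon/2}$ on a set of measure $\kappa R$. This is a contradiction for large $R$, that is, for small $\delta$. The second inequality is symmetric. ∎

### 4.4 Construction of the matrix $A$

Let $W$ be a product of two small closed balls, away from the singular points, with $\rho(K\cap W)>0$. Fix a lift of $W$ to $\mathbb R^n\times\mathbb R^{n'}$, and put $K_*=K\cap W$. If $W$ is small enough, any two of its points are neighbours and Lemma 4.5 with $\eta=1/2$ applies throughout $K_*$. In particular, $u\to0$ if and only if $v\to0$.

Suppose that $z=(x,y)$ and $z_t=(\tilde x,\tilde y)$ both lie in $K_*$. The *class* $(w,w')\in\mathbb Z^n\times\mathbb Z^{n'}$ of this return is defined by
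$$x+s(x,t)\alpha=\tilde x+w,\qquad y+s'(y,t)\alpha'=\tilde y+w'.$$
The displacement is $(-w^\perp,-w'^\perp)$. By (2.4), with $\beta<1$ as above,
$$w^\parallel=t+O(1+|t|^\beta),\qquad w'^\parallel=t+O(1+|t|^\beta). \tag{4.5}$$
For small $\eta>0$, let $\mathcal C_N$ be the set of classes with $\|w\|_N\le N^\eta$. Below, $C$ does not depend on $\eta$.

**The vectors $w$ span $\mathbb R^n$.** Divide $K_*$ into $O(N^{1-d\eta})$ cells on which $x^\perp$ varies by at most $N^{-1/d+\eta}$. One cell has measure at least a constant times $N^{-1+d\eta}$. So some orbit segment of duration $N^{1+\eta}/2$ spends at least a constant times $N^{n\eta}$ of its time in that cell.

Each value of $w$ accounts for a bounded amount of time. Hence at least a constant times $N^{n\eta}$ different vectors $w$ occur in $\mathcal C_N$. By Lemma 2.5, a hyperplane contains at most $N^{d\eta+o(1)}$ integer points with $\|w\|_N\le N^\eta$. So these vectors span $\mathbb R^n$ for large $N$.

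**Equality of the degrees.** Take a class in $\mathcal C_N$ with $w\ne0$. Then $|w|\to\infty$ as $N\to\infty$, so (4.5) gives $0<|w'|\le CN^{1+\eta}$. By (2.2) and Lemma 4.5,
$$N^{-1-\eta-o(1)}\le|w'^\perp|^{d'}\le N^{-(1-d\eta)\gamma'/\gamma+o(1)}.$$
Letting $\eta\to0$ gives $\gamma'\le\gamma$. By symmetry, $\gamma=\gamma'$. Consequently, every class in $\mathcal C_N\cup\mathcal C_{2N}$ satisfies
$$|w'^\perp|\le N^{-1/d'+C\eta},\qquad|w'^\parallel-w^\parallel|\le N^{\beta+C\eta}. \tag{4.6}$$

**Linearity.** Take $n+1$ classes $(w_i,w_i')$, $0\le i\le n$, in $\mathcal C_N\cup\mathcal C_{2N}$, with $w_1,\dots,w_n$ independent. Cramer's rule gives integers $m_i=O(N^{n\eta})$ with $m_0\ne0$ and $\sum m_iw_i=0$. By (4.6), the integer vector $\omega=\sum m_iw'_i$ satisfies
$$|\omega|\le N^{\beta+C\eta},\qquad|\omega^\perp|\le N^{-1/d'+C\eta}.$$
Since $\beta<1$, (2.2) forces $\omega=0$ if $\eta$ is small and $N$ is large. Fix such an $\eta$.

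Thus a single rational matrix sends $w$ to $w'$ for all classes in $\mathcal C_N\cup\mathcal C_{2N}$. By the spanning property, it is the same matrix $A$ for all large dyadic $N$. So
$$w'=Aw\quad\text{for all }(w,w')\in\mathcal C_N\text{ and all large dyadic }N. \tag{4.7}$$

Along classes with $w\ne0$ and $N\to\infty$, we have $w/w^\parallel\to\alpha$ and $w'/w^\parallel\to\alpha'$. Hence $A\alpha=\alpha'$. The vector $\alpha'$ lies in no proper rational subspace, so $A$ is onto and $n\ge n'$. By symmetry $n=n'$, and $A\in GL_n(\mathbb Q)$.

### 4.5 Matching the singularities

For $z=(x,y)\in K_*$ put
$$\theta_z=y-Ax,\qquad\tau^z=\tau'(A\,\cdot+\,\theta_z).$$
These functions are translates of $\tau'\circ A$, and they are periodic under $\Lambda=\mathbb Z^n\cap A^{-1}\mathbb Z^n$. Let $\kappa'$ be the constant of Proposition 4.1 for $(\tau,\tau'\circ A)$. Take a set $K'$ from Proposition 4.4 for $\kappa'$, so large that $K_{**}=K_*\cap K'$ has positive measure.

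**Close returns.** We use Boshernitzan's argument [Bo]. By (4.5), there is $t_0$ such that every return with $t\ge t_0$ has $w\ne0$. Divide $K_{**}$ into $O(N)$ cells on which $x^\perp$ varies by at most $N^{-1/d}$.

In each cell, the points that do not return to the cell at any of the times $t_0,2t_0,\dots,kt_0$ have measure at most $1/k$. Take $k=\lceil N^{1+\varepsilon}\rceil$ and apply the Borel–Cantelli lemma, for each rational $\varepsilon>0$. Together with (2.2), this shows that almost every $z\in K_{**}$ has, for all large dyadic $N$, a return to $K_{**}$ with
$$|w|\le N^{1+o(1)},\qquad|w^\perp|=N^{-1/d+o(1)}.$$
By (4.7), these returns have $w'=Aw$. Fix such a point $z$.

**Comparison of the two orbits.** Let $\varepsilon<\varepsilon_0$ be small. For every large $R$, we can choose one of these returns whose displacement satisfies $|u|=R^{-\gamma/d+\varepsilon+o(1)}$. Since $w'=Aw$, we have $v=Au-\lambda\alpha'$ with $\lambda=O(|u|)$. Therefore
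$$S_t\partial_u\tau^z(x)-S'_t\partial_v\tau'(y)=\lambda\big(\tau'(y+t\alpha')-\tau'(y)\big).$$
We have $S'_R\tau'(y)=O(R)$, so by Markov's inequality the right side is bounded outside a set of $t\in[0,R]$ of measure $o(R)$.

Put $e=u/|u|$. Proposition 4.4 now gives
$$|S_t\partial_e(\tau-\tau^z)(x)|\le C/|u|<R^{\gamma/d-\varepsilon/2}$$
for all $t\in[0,R]$ outside a set of measure less than $\kappa'R$. Compare this with Proposition 4.1 for $\varepsilon'=\varepsilon/(2\gamma+6)$. We conclude that, for every large $R$, there is a matching between $\tau$ and $\tau^z$ of size at most $R^{-\varepsilon'/100}$ at scale $R$.

The singular set of $\tau^z$ is $R^{-o(1)}$-separated at scale $R$. So the matchings for $R$ and $2R$ coincide. Hence one matching works for all large dyadic $R$, which forces $\delta_2=0$. We have proved:

**(M)** *There is a matching between $\tau$ and $\tau^z$ of finite size that moves every point parallel to $\alpha$.*

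**The transfer function.** Fix $a\in\Gamma$. By (M), $\theta_z\in\Gamma'-Aa+\mathbb R\alpha'$, which is a countable union of lines. So there is $\theta$ with $\theta_z\in\theta+\mathbb R\alpha'$ on a set of positive measure, and (M) holds for $\tau'(A\cdot+\,\theta)$ as well. The set
$$\{(\tilde x,\ A\tilde x+\theta+\sigma\alpha'):\ \tilde x\in\tilde M,\ \sigma\in\mathbb R\}\subset M\times M'$$
is invariant, so it has full $\rho$-measure.

No non-zero multiple of $\alpha'$ is rational, so a point $z$ of this set determines $\tilde x$ and $\sigma$. Thus $y=T'_{\vartheta(z)}(A\tilde x+\theta)$ for a measurable function $\vartheta$.

The point $\tilde x$ moves under the lift of $(T_t)$ to $\tilde M$. Its distribution is invariant and projects to $\mu$, so it is absolutely continuous. By ergodicity of the lifted flow, it equals $\tau\,d\tilde x$. With $s=s(\tilde x,t)$,
$$\vartheta(z_t)-\vartheta(z)=t-S'_s\tau'(A\tilde x+\theta)=S_s\tau(\tilde x)-S'_s\tau'(A\tilde x+\theta).$$

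The right side depends only on $\tilde x$ and $t$. Let $\xi(\tilde x)$ be the least median of the conditional distribution of $\vartheta$ given $\tilde x$. Then $\xi$ satisfies the same equation. By Fubini's theorem and continuity in measure, this is (1.2).

The function $\vartheta-\xi(\tilde x)$ is invariant, hence constant. Adding this constant to $\xi$ gives the required form of $\rho$.

Conversely, (1.2) says that the flows with data $(\alpha,\tau)$ and $(\alpha,\tau'(A\cdot+\,\theta))$ on $\tilde M$ are cohomologous time changes. They are therefore isomorphic, and the formula in Theorem 1 defines an ergodic joining. It is carried by the set displayed above, which is null for the product measure. ∎

**Remark 4.6.** Suppose that $\Gamma=\Gamma'=\mathbb Z^n$. Then (M) gives
$$\mathbb Z^n+\mathbb R\alpha=A^{-1}(\mathbb Z^n-\theta)+\mathbb R\alpha.$$
So $\theta\in\mathbb Z^n+\mathbb R\alpha'$, and we may take $\theta=0$. Intersecting both sides with $\mathbb Q^n$ gives $A\in GL_n(\mathbb Z)$. Thus $\tilde M=M$, the joining is the graph of an isomorphism, and $\tau$ and $\tau'\circ A$ have the same profile.

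## 5. Proof of Theorem 2

A rational matrix is determined by its value at $\alpha$, and a solution of (1.2) is unique up to a constant. By Theorem 1 and Remark 4.6, we may replace $p'$ by $p'\circ A$, and assume that $\alpha=\alpha'$ and $I_p=I_{p'}$. It remains to show that $\tau-\tau'$ is a coboundary if and only if $J_p=J_{p'}$, and that the isomorphism is then a homeomorphism.

Near $0$ we have $1/p=1/P_2-P_3/P_2^2$ plus a function of order $0$. By Lemma 2.2(ii), $1/P_2-1/P_2'=\partial_\alpha H$, with $H$ homogeneous of degree $-1$. Hence
$$f:=\tau-\tau'-\partial_\alpha(\chi H)=\chi f_0+f_1.$$
Here $f_1$ is of order $0$, and $f_0$ is odd and homogeneous of degree $-1$. In the principal value sense, $\mathcal Lf_0=g:=J_{p'}-J_p$.

**Sufficiency.** Assume that $g=0$. On the axis we have $f_0(s\alpha)=\lambda/s$ for some $\lambda$. The function $f_0-\lambda\partial_\alpha\log|x|$ vanishes on the axis and has zero line integrals. By Lemma 2.2(ii), it equals $\partial_\alpha H_0$, with $H_0$ homogeneous of degree $0$. So
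$$\tau-\tau'-\partial_\alpha\big(\chi\,(H+\lambda\log|x|+H_0)\big)$$
is of order $0$. Its mean is zero, because $\int\tau=\int\tau'$ and $n\ge3$. By Lemma 2.6, $\tau-\tau'=\partial_\alpha\xi$ with $\xi$ continuous on $M\setminus\{0\}$.

Put $\Phi(x)=T'_{\xi(x)}x$. If $\Phi(x)=x+s\alpha$, then $S_s\tau'(x)=\xi(x)$, and so $\xi(\Phi(x))=S_s\tau(x)$. Hence $y\mapsto T_{-\xi(y)}y$ is a left inverse of $\Phi$, and by symmetry a right inverse. So $\Phi$ is a homeomorphism of $M\setminus\{0\}$ that conjugates the flows. It extends to the one-point compactification $M$.

**Necessity.** Assume that $g\ne0$. The function $g$ is odd and $E\setminus\{0\}$ is connected, so $\partial_eg\not\equiv0$ for some unit vector $e\in E$.

Let $N\to\infty$ along scales at which $\mathbb Z^n$ is $c$-separated, and use the notation of Lemma 4.2 with $\eta=c$. The function $\partial_ef$ is of order $2$. So Lemma 4.2 and (4.1) give
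$$\partial_e\mathcal I_f(\zeta,\sigma)=\partial_eg(\zeta)+O(\log(1/|\zeta|))+O(1/r).$$
As $\partial_eg$ is homogeneous of degree $-1$, there is a ball $B$ of radius comparable to $r$ on which $\partial_e\mathcal I_f$ has constant sign and modulus at least $c'/r$. Hence, for every $\sigma$, $|\mathcal I_f|$ is bounded below by a positive constant on a fixed proportion of $B$.

The tube $B-[L/4,3L/4]\alpha$ embeds in $M$, and its measure is bounded below. Also $\mathcal I_f(\zeta,\sigma)=\Delta S_Lf(\zeta-\sigma\alpha)$. So $\Delta S_Lf$ does not tend to $0$ in measure.

If $f$ were a coboundary with transfer function $\xi$, we would have $\Delta S_Lf=\Delta\xi(\cdot+L\alpha)-\Delta\xi$. This does tend to $0$ in measure, since $h\to0$. Thus neither $f$ nor $\tau-\tau'$ is a coboundary. ∎

## 6. Proof of Corollaries 1.1 and 1.2

*Proof of Corollary 1.1.* After the same normalization, the two time changes are singular flows with the same frequency. If they are not disjoint, then $A=\mathrm{Id}$, and we may take $\theta=0$ by Remark 4.6. Then (1.2) says that $\phi_1$ and $\phi_2$ are cohomologous.

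In the setting of Theorem 2, apply (1.3) to $p/\phi_1$ and $p/\phi_2$. The condition on $I$ reads $\phi_1(0)=\phi_2(0)$. The condition on $J$ then says that $l/P_2$ has zero principal value line integrals, where $l$ is the differential of $\phi_1-\phi_2$ at $0$. If $\zeta$ is $P_2$-orthogonal to $\alpha$, the integral over $\zeta+\mathbb R\alpha$ equals
$$\frac{\pi\, l(\zeta)}{\sqrt{P_2(\zeta)P_2(\alpha)}}.$$
This proves the stated criterion. ∎

*Proof of Corollary 1.2.* Mixing is Proposition 4.3. For a self-joining we have $A=\mathrm{Id}$ and $\tilde M=M$, so the flow is 2-fold simple. With one singular point we may take $\theta=0$. Then $\xi$ is constant, so the flow has 2-fold minimal self-joinings.

For a weakly mixing 2-fold simple flow, every pairwise independent self-joining is the product [RT]. Hence both properties hold at all orders.

Finally, $(T_{\lambda t})$ has data $(\lambda\alpha,\tau)$. If it is not disjoint from $(T_t)$, we obtain $A$ with $A\alpha=\lambda\alpha$, and a matching as in (M). The two matched sets have the same density, so $|\det A|=1$. The induced map $\bar A$ on $\mathbb R^n/\mathbb R\alpha$ therefore has $|\det\bar A|=|\lambda|^{-1}$.

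The profiles of $\tau\circ A$ are the functions $|\lambda|^{-1}g_a\circ\bar A$. By homogeneity,
$$\operatorname{vol}\{|\lambda|^{-1}g_a\circ\bar A\ge1\}=|\lambda|^{1-d/(\gamma-1)}\operatorname{vol}\{g_a\ge1\}.$$
The matching preserves profiles, so the maxima over $a$ of the two volumes agree. Since $\gamma-1<d$, this forces $|\lambda|=1$. ∎

## References

[BU] P. Berk, C. Ulcigrai, *Disjointness of rescalings of smooth area preserving flows on surfaces*, arXiv:2606.10714.

[Bo] M. Boshernitzan, *Quantitative recurrence results*, Invent. Math. 113 (1993).

[BFKO] J. Bourgain, H. Furstenberg, Y. Katznelson, D. Ornstein, *Appendix on return-time sequences*, Publ. Math. IHÉS 69 (1989).

[DK] C. Dong, A. Kanigowski, *Rigidity of a class of smooth singular flows on $\mathbb T^2$*, arXiv:1811.00184.

[FK] B. Fayad, A. Kanigowski, *Multiple mixing for a class of conservative surface flows*, Invent. Math. 203 (2016).

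[FL] K. Frączek, M. Lemańczyk, *Ratner's property and mixing for special flows over two-dimensional rotations*, arXiv:1002.2734.

[KLU] A. Kanigowski, M. Lemańczyk, C. Ulcigrai, *On disjointness properties of some parabolic flows*, Invent. Math. 221 (2020).

[Koc] A. V. Kochergin, *On mixing in special flows over a shifting of segments and in smooth flows on surfaces*, Mat. Sb. 96 (1975).

[Kol] A. N. Kolmogorov, *On dynamical systems with an integral invariant on the torus*, Dokl. Akad. Nauk SSSR 93 (1953).

[Ra1] M. Ratner, *Horocycle flows, joinings and rigidity of products*, Ann. of Math. 118 (1983).

[Ra2] M. Ratner, *Rigid reparametrizations and cohomology for horocycle flows*, Invent. Math. 88 (1987).

[RT] V. V. Ryzhikov, J.-P. Thouvenot, *Disjointness, divisibility, and quasi-simplicity of measure-preserving actions*, Funct. Anal. Appl. 40 (2006).

[Shi] R. Shi, *Pointwise equidistribution for one parameter diagonalizable group action on homogeneous space*, Trans. Amer. Math. Soc. 373 (2020); arXiv:1405.2067.

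[Zh] Y. Zhai, *Special flow systems with the minimal self-joining property*, arXiv:2507.10962.
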